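\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\rH}{\tilde H}
\newcommand{\Ch}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\hyp}{\hat{\mathfrak h}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Link}{Link}
\DeclareMathOperator{\supp}{supp}

\title{Rationally thin boundaries of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

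\begin{document}
\maketitle

\begin{abstract}
We show that the ratio of the rational to the integral cohomological dimension of a torsion-free hyperbolic group can be any rational number in $(0,1]$, answering the question whether it can be less than $2/3$. By Bestvina--Mess \cite{BM91}, the rational dimension of the boundary of a hyperbolic group can therefore be an arbitrarily small fraction of its covering dimension.
\end{abstract}

\section{Introduction}

Write $\cd_R G$ for the cohomological dimension of a group $G$ over a ring $R$, and put $\cd G=\cd_\Z G$. One always has $\cd_\Q G\le\cd G$. The following question appears in Kapovich's list of problems on boundaries of groups.

\begin{question}[\cite{Kap07}]\label{question}
Is there a torsion-free hyperbolic group $G$ with $\cd_\Q G/\cd G<2/3$?
\end{question}

The number $2/3$ comes from an example of Bestvina and Mess \cite{BM91}, which was made hyperbolic by Dranishnikov \cite{Dra97,Dra99}.

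\begin{theorem}
There is a torsion-free hyperbolic group $G$ with $\cd_\Q G=2$ and $\cd G=3$.
\end{theorem}

The group has finite index in a right-angled Coxeter group whose nerve is a projective plane, and its boundary is a Pontryagin surface. See \cite{DL98} for related examples, and \cite{DLMR26} for convex cocompact ones. Direct powers of $G$ have the same ratio, and they are not hyperbolic. Even the weaker question whether $\cd G-\cd_\Q G$ is unbounded among hyperbolic groups, which goes back to Bestvina, appears to have remained open. In connection with it, Dranishnikov \cite{Dra07} built Markov compacta of rational dimension $1$ and large covering dimension, but these are not known to be boundaries. We know of no earlier group with a finite classifying space, hyperbolic or not, whose ratio is less than $2/3$.

We answer both questions by determining all possible ratios.

\begin{theorem}[Main result]\label{main result}
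For $k\ge1$ let
\[ r_k=\frac{5^k-1}{2},\qquad d_k=\frac{3(6^k-1)}{5}. \]
For all integers $r,d$ with $r_k\le r\le d\le d_k$ there is a torsion-free hyperbolic group $G$ with $\cd_\Q G=r$ and $\cd G=d$. In particular, every rational number in $(0,1]$ equals $\cd_\Q G/\cd G$ for some torsion-free hyperbolic group $G$.
\end{theorem}

The gap can be placed at any prime, and it is visible in the topology of the boundary.

\begin{corollary}\label{cor: boundary}
Let $p$ be a prime and let $\epsilon>0$. There is a torsion-free hyperbolic group $G$ with $\dim\partial G\ge1$ such that:
\begin{enumerate}
\item $\cd G=\cd_{\F_p}G$, and $\cd_\F G<\epsilon\cd G$ for every field $\F$ of characteristic other than $p$;
\item $\dim_\Q\partial G<\epsilon\dim\partial G$.
\end{enumerate}
\end{corollary}

Our main tool converts any finite simplicial complex $K$ into a hyperbolic group. Let $\lambda_\F(K)$ denote the Leray number of $K$ over $\F$ (Definition \ref{def: Leray}).

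\begin{theorem}[The Realization Theorem]\label{realization}
Let $K$ be a finite simplicial complex which is not a simplex. There is a torsion-free hyperbolic group $G$ such that $\cd_\F G=\lambda_\F(K)$ for every field $\F$, and $\cd G=\max_\F\lambda_\F(K)$.
\end{theorem}

If $K$ is flag and has no induced squares, one can take a finite-index subgroup of the right-angled Coxeter group of $K$, by the work of Bestvina \cite{Bes93} and Davis \cite{Dav08}; see \cite{CKV19}. The point of Theorem \ref{realization} is that it puts no such condition on $K$.

The cocycles in our lower bound resemble those of Beeker and Lazarovich \cite{BL15}. They study the boundary through cohomology at infinity, and they produce $\Z/2$-cocycles by adding up pieces of hyperplanes in a cube complex. Whether the pieces close up is decided by a finite condition on the way in which the hyperplanes meet. Here we prescribe the way in which the hyperplanes meet, so that their pieces give nontrivial classes in much higher degrees over $\Z/2$ than over $\Q$. Two ingredients come from elsewhere: the large simplicial complexes of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS06}, and the substitution of simplicial complexes studied by Ayzenberg \cite{Ayz13}.

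Section \ref{sec: preliminaries} collects the background and fixes the standing assumptions. In Section \ref{sec: substitution} we find complexes whose Leray numbers depend strongly on the field. Theorem \ref{realization} is proved in Sections \ref{sec: complex}--\ref{sec: cycle}, along the lines described in Section \ref{sec: outline}. The two parts are combined in Section \ref{sec: main}.

Here is an example which already answers Question \ref{question}. Let $M$ be the six-vertex triangulation of the projective plane. Take a $6\times6$ array of vertices, and identify both the set of rows and each single row with the vertex set of $M$. Given a subset $S$ of the array, call a row \emph{bad} if its intersection with $S$ is not a face of $M$. Declare $S$ to be a face of $K$ if its bad rows form a face of $M$.

The complex $K$ has the homology of a join of seven projective planes, one for each row and one for the set of rows. Hence it carries a mod $2$ class in degree $20$. On the other hand, a full subcomplex which meets all six rows is rationally acyclic, because $M$ is. So only five rows can contribute to rational homology, which therefore vanishes above degree $11$ in every full subcomplex. Theorem \ref{realization} gives a hyperbolic group with
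\[ \cd_\Q G=2+5\cdot2=12,\qquad \cd G=3+6\cdot3=21. \]
Note that $K$ is far from flag, since its minimal non-faces have nine vertices. Passing to the barycentric subdivision would raise all its Leray numbers to at least $\dim K=26$.

\section{Preliminaries}\label{sec: preliminaries}

A \emph{complex} is a finite abstract simplicial complex. The empty set is a face of every complex. Reduced homology is the homology of the augmented chain complex, so the complex $\{\emptyset\}$ has $\rH_{-1}\ne0$.

\subsection{Leray numbers}

For a complex $K$ and a set $A$, let $K[A]$ be the full subcomplex consisting of the faces contained in $A$. Write $K-v$ for the full subcomplex on the vertices other than $v$. Given a field $\F$, put
\[ P_K(t)=\sum_{n\ge0}\dim\rH_{n-1}(K;\F)\,t^n. \]
The K\"unneth formula for joins says that $P_{K*L}=P_KP_L$.

\begin{definition}[Leray number]\label{def: Leray}
The \emph{Leray number} $\lambda_\F(K)$ is the largest $n$ such that $\rH_{n-1}(K[A];\F)\ne0$ for some set $A$ of vertices.
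\end{definition}

This number depends only on $K$ and the characteristic of $\F$. If $K$ is not a simplex then $\lambda_\F(K)\ge1$, because a minimal non-face spans the boundary of a simplex. The next lemma is standard; see \cite{KM06}.

\begin{lemma}\label{lem: links}
For every vertex $v$ of $K$,
\[ \max\{\lambda_\F(K-v),\lambda_\F(\Link v)\}\ \le\ \lambda_\F(K)\ \le\ \max\{\lambda_\F(K-v),\lambda_\F(\Link v)+1\}. \]
In particular, $\rH_{n-1}(\Link\rho;\F)=0$ for every face $\rho$ of $K$ and every $n>\lambda_\F(K)$.
\end{lemma}

\begin{proof}
Clearly $\lambda_\F(K-v)\le\lambda_\F(K)$. Let $v\notin A$ and put $L=(\Link v)[A]$. The complex $K[A\cup v]$ is obtained from $K[A]$ by coning off $L$, so there is an exact sequence
\[ \rH_n(K[A\cup v])\to\rH_{n-1}(L)\to\rH_{n-1}(K[A])\to\rH_{n-1}(K[A\cup v])\to\rH_{n-2}(L). \]
The first three terms give $\lambda_\F(\Link v)\le\lambda_\F(K)$, and the last three give the upper bound on $\lambda_\F(K)$. The final assertion follows by taking links one vertex at a time.
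\end{proof}

\subsection{Large complexes}

\begin{definition}
A complex is \emph{$7$-large} if it is flag and its $1$-skeleton has no induced cycle of length $4$, $5$ or $6$.
\end{definition}

Links and full subcomplexes of a $7$-large complex are $7$-large. We use two results of Januszkiewicz and \'Swi\k{a}tkowski.

\begin{theorem}[{\cite[Theorems 2.1 and 4.1]{JS06}}]\label{thm: systolic}
A finite connected $7$-large complex is aspherical, and its fundamental group is hyperbolic.
\end{theorem}

\begin{theorem}[{\cite[Theorem H and Proposition 19.1]{JS06}}]\label{thm: existence}
For all $m\ge1$ and $q\ge2$ there is a finite $7$-large complex $\Sigma$ with an action of a finite group, such that an $m$-simplex $\Delta$ is a strict fundamental domain, the stabilizer of $\Delta$ is trivial, and the stabilizer of each codimension-$1$ face of $\Delta$ has order $q$.
\end{theorem}

The cited theorem is phrased for simplices of groups. Given finite groups on the codimension-$1$ faces of a simplex, it extends them to a simplex of finite groups, with trivial group on the top face, in which the links in all local developments are $7$-large. To obtain the statement above, place $\Z/q$ on every codimension-$1$ face of an $(m+1)$-simplex. Then let $\Sigma$ be the link of a vertex in its local development, with the action of the vertex group.

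\begin{definition}
The \emph{face complex} of $\Sigma$ has a vertex for each non-empty simplex of $\Sigma$. Vertices $\tau_1,\ldots,\tau_j$ span a simplex if $\tau_1\cup\dots\cup\tau_j$ is a simplex of $\Sigma$.
\end{definition}

The following lemma is known (see \cite{JS10}), and we include its short proof.

\begin{lemma}\label{lem: face complex}
The face complex of a $7$-large complex $\Sigma$ is $7$-large.
\end{lemma}

\begin{proof}
If simplices of $\Sigma$ pairwise span simplices, then any two distinct vertices of their union are adjacent. So the face complex is flag.

Suppose that it has an induced cycle $\tau_1,\ldots,\tau_\ell$ with $4\le\ell\le6$, and choose one for which $\sum|\tau_i|$ is minimal. As $\Sigma$ has no such cycle, we may assume that $|\tau_1|\ge2$. Since $\Sigma$ is flag and $\tau_1\cup\tau_3$ is not a simplex, there is $u\in\tau_1$ such that $\{u\}\cup\tau_3$ is not a simplex. Let $j\ge4$ be the least index for which $\{u\}\cup\tau_j$ is a simplex. It exists because $\{u\}\cup\tau_\ell$ is a simplex.

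Now $\tau_2,\ldots,\tau_j$ is an induced path, and $\{u\}$ spans a simplex with its two endpoints and with none of its inner vertices. In particular $\{u\}$ is not on the path. Hence $\{u\},\tau_2,\ldots,\tau_j$ is an induced cycle of length $j$, where $4\le j\le\ell$. This contradicts minimality.
\end{proof}

\subsection{Cohomology at infinity}

For a compact space $Z$, let $\dim Z$ be its covering dimension and $\dim_\F Z$ its cohomological dimension over $\F$. The next theorem relates these invariants of the boundary to the group.

\begin{theorem}[{\cite[Corollaries 1.3 and 1.4]{BM91}; see also \cite{Dra06}}]\label{thm: BM}
Let $G$ be a nontrivial torsion-free hyperbolic group and let $\F$ be a field. Then $H^n(G;\F G)$ is isomorphic to the reduced \v{C}ech cohomology $\check H^{n-1}(\partial G;\F)$. Moreover, $\dim\partial G=\cd G-1$ and $\dim_\F\partial G=\cd_\F G-1$.
\end{theorem}

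\subsection{Summary of preliminaries}\label{subsec: summary}

The following data are fixed in Sections \ref{sec: outline}--\ref{sec: cycle}.
\begin{itemize}
\item A complex $K$ which is not a simplex, with ordered vertex set $V$, and the integer $q=|V|+1$.
\item A finite $7$-large complex $\Sigma$, given by Theorem \ref{thm: existence} with $m=|V|-1$. After identifying the vertices of $\Delta$ with $V$, it has the following properties.
\begin{itemize}
\item Each vertex of $\Sigma$ has a \emph{colour} in $V$. Every simplex lies in a \emph{chamber}, that is, a simplex with exactly one vertex of each colour.
\item For each chamber $c$ and each $v\in V$, exactly $q$ chambers have the same vertices as $c$ in all colours other than $v$. They form the \emph{$v$-class} of $c$.
\item A finite group acts on $\Sigma$, preserves colours, and is transitive on the set $\Ch$ of chambers.
\end{itemize}
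\end{itemize}
The \emph{cotype} of a simplex of $\Sigma$ is the set of colours which do not occur in it.

\section{Substitution and Leray numbers}\label{sec: substitution}

In this section we construct the complexes to which the Realization Theorem will be applied.

\begin{definition}[substitution]
Let $K$ be a complex whose faces are subsets of a finite set $V$. For each $v\in V$ let $L_v$ be a complex with non-empty vertex set $W_v$, where the sets $W_v$ are disjoint from each other and from $V$. The complex $K(L_v)_{v\in V}$ consists of the sets $S\subseteq\bigcup_vW_v$ such that
\[ \{v\in V\mid S\cap W_v\notin L_v\}\in K. \]
If $V$ is the vertex set of $K$ and every $L_v$ is a copy of $L$, we denote this complex by $K\circ L$.
\end{definition}

The next lemma is due to Ayzenberg \cite{Ayz13}.

\begin{lemma}\label{lem: substitution}
The polynomial $P$ of $K(L_v)_{v\in V}$ equals $P_K\prod_{v\in V}P_{L_v}$.
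\end{lemma}

\begin{proof}
Let $J$ be the join of all the $L_v$, and choose vertices $w_v\in W_v$. Sending $v$ to $w_v$ and fixing $J$ defines a simplicial map
\[ \psi_K:K*J\to K(L_v)_{v\in V}. \]
It suffices to show that $\psi_K$ is an isomorphism on reduced homology. We use induction on the number of faces of $K$, keeping $V$ fixed.

If $K=\{\emptyset\}$, then $\psi_K$ is the identity of $J$. If $K$ is a non-empty simplex with a vertex $v$, then the two sides are cones, with apexes $v$ and $w_v$. Otherwise $K$ is the union of two proper subcomplexes. Both sides of $\psi_K$ commute with unions and intersections in the variable $K$, so the Mayer--Vietoris sequence and the five lemma complete the induction.
\end{proof}

\begin{proposition}\label{prop: Leray of substitution}
If $\lambda_\F(L)\ge1$, then
\[ \lambda_\F(K\circ L)=\max\big\{\deg P_{K[A]}+|A|\,\lambda_\F(L)\ \big|\ A\subseteq V,\ P_{K[A]}\ne0\big\}. \]
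\end{proposition}

\begin{proof}
Let $B$ be a set of vertices of $K\circ L$. Put $B_v=B\cap W_v$ and $A=\{v\mid B_v\ne\emptyset\}$. By definition, $(K\circ L)[B]$ is the result of substituting the complexes $L_v[B_v]$, $v\in A$, into $K[A]$. By Lemma \ref{lem: substitution}, its polynomial is
\[ P_{K[A]}\prod_{v\in A}P_{L_v[B_v]}. \]
This gives the upper bound. The bound is attained by choosing, for each $v\in A$, a set $B_v$ with $\deg P_{L_v[B_v]}=\lambda_\F(L)$. Such a set is non-empty because $\lambda_\F(L)\ge1$.
\end{proof}

We now iterate. Amplifying a gap by repeated composition is a familiar device in the theory of Boolean functions; see for example \cite{NW95}.

Let $p$ be a prime. Let $M$ be a triangulation, with $s$ vertices, of the space obtained by attaching a disc to a circle by a map of degree $p$. Define
\[ M_1=M,\qquad M_{k+1}=M\circ M_k. \]

\begin{proposition}\label{prop: gap}
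If $\F$ has characteristic $p$, then
\[ \lambda_\F(M_k)=3(1+s+\dots+s^{k-1}). \]
For every other field,
\[ 1\le\lambda_\F(M_k)\le2\big(1+(s-1)+\dots+(s-1)^{k-1}\big). \]
If $p=2$ and $M$ is the six-vertex projective plane, then $\lambda_\F(M_k)$ equals $d_k$ in characteristic $2$ and $r_k$ in every other characteristic.
\end{proposition}

\begin{proof}
No $M_k$ is a simplex: by induction, in the whole vertex set of $M_{k+1}$ every block is a non-face of $M_k$, and the set of all blocks is a non-face of $M$. So all the Leray numbers are positive, and Proposition \ref{prop: Leray of substitution} applies.

Since $M$ is $2$-dimensional, $\deg P_{M[A]}\le3$ for all $A$. In characteristic $p$, equality holds when $A$ is the whole vertex set. Thus $\lambda_\F(M_1)=3$ and $\lambda_\F(M_{k+1})=3+s\lambda_\F(M_k)$.

In any other characteristic $M$ is acyclic, so $P_{M[A]}\ne0$ forces $|A|\le s-1$. Moreover $H_2(M[A];\F)$ embeds in $H_2(M;\F)=0$, so $\deg P_{M[A]}\le2$. Thus $\lambda_\F(M_1)\le2$ and $\lambda_\F(M_{k+1})\le2+(s-1)\lambda_\F(M_k)$.

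For the six-vertex projective plane these two inequalities are equalities, because $M-v$ is homotopy equivalent to a circle. Summing the geometric series gives $d_k$ and $r_k$.
\end{proof}

\section{Outline of the proof of the Realization Theorem}\label{sec: outline}

Suppose first that $K$ is flag. The Davis complex of its right-angled Coxeter group is tiled by copies of a cubical cone on $K$, and the hyperplanes which meet a tile cross according to $K$. Contractibility comes from Gromov's link condition. That condition fails at the cone point as soon as $K$ is not flag.

We keep the tiles and change the rule for gluing them. There will be one tile for each chamber of $\Sigma$, and tiles will be glued as the chambers are. The resulting cube complex $X$ is in general not non-positively curved. However, it has a cover whose nerve is a full subcomplex of the face complex of $\Sigma$. This nerve is $7$-large whatever $K$ is, so $X$ is aspherical with hyperbolic fundamental group (Section \ref{sec: complex}).

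The dimensions are then read off from $K$. The complex $X$ is assembled from cones on links of $K$, which gives the upper bound (Section \ref{sec: upper}). For the lower bound, a simplicial cocycle on a full subcomplex of $K$ is a recipe for adding up pieces of intersections of hyperplanes to a cocycle on $X$ (Section \ref{sec: cocycles}). We show that this cocycle is nontrivial by evaluating it on a weighted sum over the tiles (Section \ref{sec: cycle}).

\section{The cube complex and its nerve}\label{sec: complex}

\subsection{Tiles}

For a complex $L$ whose faces are subsets of $V$, put
\[ D(L)=\{x\in[0,1]^V\mid\supp x\in L\},\qquad D^1(L)=\{x\in D(L)\mid x_v=1\text{ for some }v\}. \]
These are subcomplexes of the cube $[0,1]^V$. Radial projection identifies $D^1(L)$ with the geometric realization of $L$, and $D(L)$ is the cone on $D^1(L)$ with apex $0$.

We orient cubes and simplices using the order on $V$. The cubes of $D(L)$ which are not in $D^1(L)$ are the cubes $[0,1]^\sigma$ with $\sigma\in L$, where the coordinates outside $\sigma$ are $0$. Hence the cellular chain complex of the pair $(D(L),D^1(L))$ is the augmented simplicial chain complex of $L$, with degrees raised by one and differential changed by a global sign.

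\begin{definition}
Let $X$ be the quotient of $\Ch\times D(K)$ in which $(c,x)$ and $(c',x)$ are identified whenever $c$ and $c'$ have the same vertex of colour $v$ for every $v$ with $x_v<1$. We write $[c,x]$ for the class of $(c,x)$. The image of $\{c\}\times D(K)$ is the \emph{tile} of $c$.
\end{definition}

This is a version of the basic construction of \cite[Chapter 5]{Dav08}. The space $X$ is a finite regular cell complex. Its cells are the images $[c,Q]$ of the sets $\{c\}\times Q$, where $Q$ is a cube of $D(K)$. The map $[c,x]\mapsto x$ is injective on each tile.

For a vertex $u$ of $\Sigma$ of colour $v$, we call
\[ \hyp_u=\{[c,x]\mid u\in c,\ x_v=1/2\} \]
the \emph{hyperplane} of $u$. It is a union of midcubes, and it need not be connected. The hyperplanes of a set of vertices of a chamber have a common point exactly when the colours of these vertices form a face of $K$.

\begin{example}
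If $K$ is discrete, then $X$ is the incidence graph of the chambers and the codimension-$1$ simplices of $\Sigma$. If $K$ is the boundary of the simplex on $V$, then $X$ is a cubical subdivision of $\Sigma$.
\end{example}

\subsection{The nerve}

Let $\T$ be the set of simplices of $\Sigma$ whose cotype is a face of $K$. These simplices are non-empty, since $V\notin K$. For $\tau\in\T$ of cotype $\rho$, consider the subcomplex
\[ O_\tau=\{[c,x]\mid\tau\subseteq c,\ \supp x\subseteq\rho\}. \]

\begin{lemma}\label{lem: cover}
The subcomplexes $O_\tau$, $\tau\in\T$, are contractible and cover $X$. If $\tau\cup\tau'$ is a simplex of $\Sigma$, then it belongs to $\T$ and $O_\tau\cap O_{\tau'}=O_{\tau\cup\tau'}$. Otherwise $O_\tau\cap O_{\tau'}=\emptyset$.
\end{lemma}

\begin{proof}
A point $[c,x]$ lies in $O_\tau$, where $\tau$ is the face of $c$ of cotype $\supp x$. So the sets cover $X$.

Let $1_\rho$ be the characteristic vector of $\rho$. The homotopy $[c,(1-t)x+t1_\rho]$ is well defined on $O_\tau$, because coordinates which equal $1$ remain equal to $1$. It ends at $[c,1_\rho]$, which is the same point for all chambers $c\supseteq\tau$. So $O_\tau$ is contractible.

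Let $\tau'$ have cotype $\rho'$, and suppose that $[c,x]=[c',x]$ with $\tau\subseteq c$, $\tau'\subseteq c'$ and $\supp x\subseteq\rho\cap\rho'$. If $v$ is a colour of $\tau'$, then $x_v=0$, so $c$ and $c'$ have the same vertex of colour $v$. Hence $\tau\cup\tau'\subseteq c$. Thus $\tau\cup\tau'$ is a simplex, its cotype is $\rho\cap\rho'\in K$, and the point lies in $O_{\tau\cup\tau'}$. Conversely, if $\tau\cup\tau'$ is a simplex, then it has this cotype and $O_{\tau\cup\tau'}\subseteq O_\tau\cap O_{\tau'}$.
\end{proof}

\begin{proposition}\label{prop: aspherical}
The components of $X$ are pairwise isomorphic and aspherical. Their fundamental group $G$ is torsion-free and hyperbolic.
\end{proposition}

\begin{proof}
By Lemma \ref{lem: cover}, all non-empty intersections of the sets $O_\tau$ are contractible, and the nerve of the cover is the full subcomplex of the face complex of $\Sigma$ spanned by $\T$. By the nerve theorem \cite[Theorem 10.6]{Bjo95}, $X$ is homotopy equivalent to this nerve. The nerve is $7$-large by Lemma \ref{lem: face complex}. So Theorem \ref{thm: systolic} shows that every component of $X$ is aspherical with hyperbolic fundamental group. The group is torsion-free because it has a finite classifying space.

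Finally, the tiles are connected, and the finite group of Subsection \ref{subsec: summary} acts on $X$ and permutes them transitively. Therefore it permutes the components transitively.
\end{proof}

From now on $G$ denotes this group.

\section{The upper bound}\label{sec: upper}

The argument in this section adapts Bestvina's treatment of Coxeter groups \cite{Bes93}. See \cite{PP20} for general actions with a strict fundamental domain.

\begin{lemma}\label{lem: vanishing}
Let $E$ be a $\Z G$-module and let $n\ge0$. Suppose that $\rH^{n-1}(\Link\rho;E)=0$ for all $\rho\in K$, where $E$ is regarded as an abelian group. Then $H^n(G;E)=0$.
\end{lemma}

\begin{proof}
Let $X_0$ be a component of $X$. By Proposition \ref{prop: aspherical}, $H^n(G;E)=H^n(X_0;E)$, with local coefficients. Let $X_j$ be the subcomplex of $X_0$ consisting of the points $[c,x]$ such that at least $j$ coordinates of $x$ equal $1$. It is empty for large $j$.

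For $\tau\in\T$ of cotype $\rho$, choose a chamber $c\supseteq\tau$ and put
\[ D_\tau=\{[c,x]\mid x_v=1\text{ for all }v\in\rho\}. \]
This subcomplex does not depend on $c$. Forgetting the coordinates in $\rho$ identifies it with $D(\Link\rho)$. Under this identification, the points with more than $|\rho|$ coordinates equal to $1$ form $D^1(\Link\rho)$.

A point $[c,x]$ of $X_j\setminus X_{j+1}$ lies in exactly one $D_\tau$ whose cotype has $j$ elements: $\tau$ must be the face of $c$ of cotype $\{v\mid x_v=1\}$. Since $D_\tau$ is contractible, the local system is trivial on it. By excision, $H^n(X_j,X_{j+1};E)$ is therefore a direct sum of groups of the form
\[ H^n\big(D(\Link\rho),D^1(\Link\rho);E\big)\cong\rH^{n-1}(\Link\rho;E)=0. \]
The exact sequences of the pairs $(X_j,X_{j+1})$ now give $H^n(X_j;E)=0$ for all $j$, by downward induction.
\end{proof}

\begin{corollary}\label{cor: upper}
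For every field $\F$ we have $\cd_\F G\le\lambda_\F(K)$. Moreover, $\cd G\le\max_\F\lambda_\F(K)$.
\end{corollary}

\begin{proof}
Let $E$ be an $\F G$-module and let $n>\lambda_\F(K)$. By Lemma \ref{lem: links},
\[ \rH^{n-1}(\Link\rho;E)=\operatorname{Hom}_\F\big(\rH_{n-1}(\Link\rho;\F),E\big)=0 \]
for every $\rho\in K$. So $H^n(G;E)=0$ by Lemma \ref{lem: vanishing}.

Now let $\lambda=\max_\F\lambda_\F(K)$ and let $i\ge\lambda$. For every prime $p$, the group $\rH^i(\Link\rho;\Z)\otimes\F_p$ embeds in $\rH^i(\Link\rho;\F_p)=0$. Being finitely generated, $\rH^i(\Link\rho;\Z)$ vanishes. As this holds for all $i\ge\lambda$, the universal coefficient theorem gives $\rH^i(\Link\rho;E)=0$ for all $i\ge\lambda$ and all abelian groups $E$. Lemma \ref{lem: vanishing} then gives $\cd G\le\lambda$.
\end{proof}

\section{Cocycles from pieces of hyperplanes}\label{sec: cocycles}

Fix a field $\F$, a non-empty set $A\subseteq V$, and a simplex $\tau$ of $\Sigma$ whose set of colours is $A$. Let $u_v$ be the vertex of $\tau$ of colour $v$. To a face $\sigma$ of $K[A]$ we associate the \emph{piece}
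\[ \hyp_\sigma=\{[c,x]\mid\tau\subseteq c,\ x_v=1/2\text{ for }v\in\sigma,\ x_w\le1/2\text{ for }w\in A\setminus\sigma\}. \]
It is a part of the intersection of the hyperplanes $\hyp_{u_v}$, $v\in\sigma$, and it ends where it meets the other hyperplanes $\hyp_{u_w}$.

Let $n\ge1$, and let $a$ be a simplicial $(n-1)$-cochain on $K[A]$, that is, an $\F$-valued function on the faces with $n$ vertices. We define an $n$-cochain $\alpha$ on $X$ by adding up the pieces with weights $a(\sigma)$.

\begin{definition}\label{def: cocycle}
Let $[c,Q]$ be an $n$-cube of $X$, and let $\sigma$ be the set of coordinates which vary on $Q$. Put $\alpha([c,Q])=a(\sigma)$ if $\sigma\subseteq A$, $\tau\subseteq c$, and $x_w=0$ on $Q$ for all $w\in A\setminus\sigma$. Otherwise put $\alpha([c,Q])=0$.
\end{definition}

The three conditions say that $\sigma$ is a face of $K[A]$ and that $\hyp_\sigma$ passes through the centre of the cube. The next claim shows that the pieces close up if their weights do. It resembles the construction of cocycles from grids in \cite{BL15}.

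\begin{claim}\label{claim: cocycle}
If $a$ is a cocycle, then $\alpha$ is a cocycle.
\end{claim}

\begin{proof}
Define a map $f:X\to D(K[A])/D^1(K[A])$ as follows. If $\tau\subseteq c$, send $[c,x]$ to the class of the restriction $x|_A$. Otherwise send it to the base point.

To see that $f$ is well defined, suppose that $[c,x]=[c',x]$. If $x_v<1$ for all $v\in A$, then $c$ and $c'$ have the same vertices in the colours of $A$, so either both contain $\tau$ or neither does. If $x_v=1$ for some $v\in A$, then both rules give the base point. The map is continuous and cellular on each tile, hence on $X$.

By Section \ref{sec: complex}, we may regard $a$ as a cellular $n$-cocycle on the target of $f$. An $n$-cube which satisfies the conditions of Definition \ref{def: cocycle} is mapped onto the cell $[0,1]^\sigma$ with degree $1$. Every other $n$-cube is mapped into the $(n-1)$-skeleton. Thus $\alpha=f^*a$, which is a cocycle.
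\end{proof}

\section{Balanced weights and the lower bound}\label{sec: cycle}

We keep $\F$ and $A$ as in the previous section, but we will choose $\tau$. Let $\pi$ be a simplex of $\Sigma$ of cotype $A$; it is empty if $A=V$. Let $\Ch_\pi$ be the set of chambers which contain $\pi$. For every $v\in A$, the set $\Ch_\pi$ is a union of $v$-classes.

\begin{definition}
A function $\phi:\Ch_\pi\to\F$ is \emph{balanced} if, for every $v\in A$, its sum over each $v$-class in $\Ch_\pi$ is zero.
\end{definition}

In a Coxeter group this role is played by the sign character, which records the parity of the number of walls crossed. Here a count replaces it, and this is the reason for taking $q>|V|$.

\begin{lemma}\label{lem: balanced}
There is a non-zero balanced function.
\end{lemma}

\begin{proof}
The definition consists of $|A|\,|\Ch_\pi|/q$ homogeneous linear equations in $|\Ch_\pi|$ unknowns, and $|A|<q$.
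\end{proof}

\begin{proposition}\label{prop: lower}
If $n\ge1$ and $\rH_{n-1}(K[A];\F)\ne0$, then $H^n(G;\F)\ne0$.
\end{proposition}

\begin{proof}
Choose a reduced $(n-1)$-cycle $z$ and an $(n-1)$-cocycle $a$ on $K[A]$ with $a(z)\ne0$. Choose a balanced function $\phi$ and a chamber $c_0\in\Ch_\pi$ with $\phi(c_0)\ne0$. Let $\tau$ be the face of $c_0$ whose set of colours is $A$, and let $\alpha$ be the cocycle of Claim \ref{claim: cocycle}.

Consider the cubical chain
\[ b=\sum_\sigma z(\sigma)\,[0,1]^\sigma \]
in $D(K[A])\subseteq D(K)$. Since $z$ is a cycle, $\partial b$ is supported in $D^1(K[A])$. Let $[c,b]$ be the copy of $b$ in the tile of $c$, and put
\[ \zeta=\sum_{c\in\Ch_\pi}\phi(c)\,[c,b]. \]

We claim that $\zeta$ is a cycle. Let $Q$ be a cube which occurs in $\partial b$. There is $v\in A$ such that $x_v=1$ on $Q$. The oriented cube $[c,Q]$ therefore depends only on the $v$-class of $c$. As $\phi$ is balanced, $\sum_c\phi(c)[c,Q]=0$. Summing over $Q$ gives $\partial\zeta=0$.

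By Definition \ref{def: cocycle}, $\alpha([c,b])$ equals $a(z)$ if $\tau\subseteq c$, and is zero otherwise. Since $\pi\cup\tau=c_0$, the only chamber of $\Ch_\pi$ which contains $\tau$ is $c_0$. Hence
\[ \alpha(\zeta)=\phi(c_0)\,a(z)\ne0. \]
So $H^n(X;\F)\ne0$. By Proposition \ref{prop: aspherical}, every component of $X$ is a $K(G,1)$, and the proposition follows.
\end{proof}

\begin{remark}
When $A=V$, the cocycle $\alpha$ is supported in the open part of a single tile. It lifts to a compactly supported cocycle on the universal cover, and this lift pairs nontrivially with the locally finite cycle above $\zeta$. By Theorem \ref{thm: BM}, the pieces of hyperplanes then define a non-zero class at infinity, in $\check H^{n-1}(\partial G;\F)$. This is the case that detects the mod $p$ dimension for the complexes $M_k$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{realization}]
The group $G$ is torsion-free and hyperbolic by Proposition \ref{prop: aspherical}, and its construction does not involve a field. Given $\F$, put $n=\lambda_\F(K)\ge1$ and choose $A$ with $\rH_{n-1}(K[A];\F)\ne0$. The set $A$ is non-empty, so Proposition \ref{prop: lower} gives $\cd G\ge\cd_\F G\ge\lambda_\F(K)$. The opposite inequalities are Corollary \ref{cor: upper}.
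\end{proof}

\section{The main result}\label{sec: main}

\begin{proof}[Proof of Theorem \ref{main result}]
Let $M$ be the six-vertex projective plane. By Proposition \ref{prop: gap}, the Leray number of $M_k$ is $d_k$ in characteristic $2$ and $r_k$ in every other characteristic.

Start with $M_k$, and repeatedly replace the current complex $L$ by $L-v$ or $\Link v$, for some vertex $v$, choosing whichever has the larger $\lambda_{\F_2}$. By Lemma \ref{lem: links}, no step increases any Leray number, and each step lowers $\lambda_{\F_2}$ by at most $1$. The number of vertices decreases, so $\lambda_{\F_2}$ eventually reaches $0$. At some stage we therefore have a complex $L$ with $\lambda_{\F_2}(L)=d$, and with $\lambda_\F(L)\le r_k$ in every characteristic other than $2$.

Let $K$ be the disjoint union of $L$ and the boundary of an $r$-simplex. Then $\lambda_\F(K)=\max\{\lambda_\F(L),r\}$ for every $\F$. This equals $d$ in characteristic $2$ and $r$ otherwise. Theorem \ref{realization} gives a torsion-free hyperbolic group with $\cd_\Q G=r$ and $\cd G=d$.

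Finally, let $0<i\le j$ be integers, and put $t=\lfloor d_k/j\rfloor$. Since $r_k/d_k\to0$, for large $k$ we have $r_k\le it\le jt\le d_k$. Taking $r=it$ and $d=jt$ gives the ratio $i/j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: boundary}]
We may assume that $\epsilon<1$. Apply Theorem \ref{realization} to the complex $M_k$ associated with the prime $p$. By Proposition \ref{prop: gap}, $\cd G=\cd_{\F_p}G\ge3$, and in every other characteristic
\[ \frac{\cd_\F G}{\cd G}\le\frac{2\big(1+(s-1)+\dots+(s-1)^{k-1}\big)}{3\big(1+s+\dots+s^{k-1}\big)}. \]
The right-hand side tends to $0$ as $k\to\infty$, which proves (1). For (2), Theorem \ref{thm: BM} gives
\[ \frac{\dim_\Q\partial G}{\dim\partial G}=\frac{\cd_\Q G-1}{\cd G-1}\le\frac{\cd_\Q G}{\cd G}<\epsilon.\qedhere \]
\end{proof}

\begin{remark}
In the extreme examples of Theorem \ref{main result}, $\cd G$ grows like $(\cd_\Q G)^{\log_56}$. We do not know whether $\cd G$ can be unbounded while $\cd_\Q G$ stays fixed. By Theorem \ref{realization}, it would suffice to find complexes whose Leray numbers behave in this way. The proof also leaves open whether a ratio below $2/3$ occurs for Coxeter groups.
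\end{remark}

\end{document}
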